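\documentclass[reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,geometry,hyperref}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{nota}[equation]{Notation}
\newtheorem{conv}[equation]{Convention}
\newtheorem{rem}[equation]{Remark}
\newcommand{\newterm}[1]{\emph{\textbf{#1}}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\Z}{\mathbb{Z}}

\title{Tarski's alternative for complete Boolean algebras\\ and large cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
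\noindent
Tarski's theorem says that a group acting on a set either preserves a finitely additive probability measure or gives rise to a paradoxical decomposition. Problem 395Z in Fremlin's \emph{Measure Theory} asks whether this remains true when the power set is replaced by an arbitrary complete Boolean algebra.

We show that the answer is independent of $\ZFC$, provided that a Woodin cardinal is consistent. The answer is positive if there is no inaccessible cardinal, and also if $V=L$. It is negative in $\HOD$ if all ordinal definable games are determined. Large cardinals cannot be avoided here, since any counterexample yields a model with a measurable cardinal. In $\ZFC$ alone, we obtain Tarski's theorem for all complete Boolean algebras that preserve $\omega_1$, and in particular for all those with the countable chain condition.
\end{abstract}

\tableofcontents

\section{Introduction}

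\subsubsection*{Motivation}

A set that can be cut into finitely many pieces and reassembled into two copies of itself carries no invariant finitely additive probability measure. Tarski~\cite{Tar} proved that this is the only obstruction. His theorem ties the Banach--Tarski paradox to amenability, but it gives no control over the pieces.

One would often like the pieces to be measurable, or to have the Baire property, and to disregard negligible sets. Both the measure and the decomposition then live on a Boolean algebra. Power sets, probability algebras and category algebras are all complete, and completeness is what the usual exhaustion arguments need. This suggests the following problem, posed in~\cite[395Z]{Fre}.

\begin{quote}
\emph{Let a group act on a nonzero complete Boolean algebra, and suppose that the unit has no finite paradoxical decomposition. Must there be an invariant finitely additive probability measure?}
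\end{quote}

By Stone duality, this asks whether every action on an extremally disconnected compact space has either an invariant Radon probability measure or a paradoxical decomposition into clopen sets. The purpose of this paper is to show that the answer depends on large cardinals.

\subsubsection*{Related work}

The classical proof of Tarski's theorem uses a cancellation law for equidecomposability~\cite{Wag}. This law can fail when the pieces are restricted~\cite{Tru,GL}. For clopen subsets of a zero-dimensional compact metrizable space, Ara and Exel~\cite{AE} showed that the theorem itself fails. Infinite algebras of this kind are never complete.

The closest positive results come from descriptive combinatorics. Marks and Unger~\cite{MU} proved that a paradoxical action by Borel automorphisms of a Polish space has a Baire measurable paradoxical decomposition. Bernshteyn, Bowen and Weilacher~\cite{BBW} recently constructed measurable matchings in unbalanced bipartite Borel graphs, for arbitrary probability measures. The matching theorems of these two papers give the halving property defined below, and hence Tarski's theorem, for the category algebra and the measure algebra of the unit interval. As in~\cite{BBW}, we construct a family of candidate matchings depending on a global parameter. There, a good parameter is found by Fubini's theorem. Here, no measure is available, and we arrange instead that each orbit excludes only countably many parameters.

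On the negative side, we use the determinacy method of Marks~\cite{Mar}. It rules out Borel matchings in unbalanced graphs, and~\cite{BBW} also contains an unbalanced graph with no Borel matching at bounded distance. Our games are played on a variant of the $(2,3)$-dynamical system of Ara, Exel and Katsura~\cite{AEK}. Other borrowed arguments are credited where they occur.

\subsubsection*{Overview}

Our results are collected in Table~\ref{tab:results}. The positive ones hold for every element of the algebra, whereas the counterexample already concerns the unit.

\begin{table}[ht]
\centering
\begin{tabular}{c|c|c|c}
\emph{Setting} & \emph{Complete algebras} & \emph{Tarski's theorem} & \emph{Reference}\\
\midrule
$\ZFC$ & ccc, or preserving $\omega_1$ & holds & \ref{cor:small}\\
no inaccessible cardinal & all & holds & \ref{cor:small}\\
$V=L$, or no $0^\sharp$ & all & holds & \ref{cor:sharp}\\
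$\HOD$, under OD determinacy & a Vop\v{e}nka algebra & fails & \ref{thm:counter}
\end{tabular}
\caption{Tarski's theorem for complete Boolean algebras.}
\label{tab:results}
\end{table}

For the positive results, we reduce the theorem to a problem about $4$-regular graphs: each vertex has to pick an incident edge, and no edge may be picked twice. The graph lives on the orbit of a generic ultrafilter, and the choice must be definable from the orbit without singling out one of its points. If this is impossible, then it is already impossible on a component that is a tree.

We cut such a tree into countably many infinite \emph{cells}. Any definable rule that awards each edge between two cells to one of its sides must leave some cell with nothing. We then attach a rule to each subset of an ordinal, in such a way that a cell can lose under at most one of them. This forces large power sets of the ground model to become countable, which produces an inaccessible cardinal. Other rules turn the losing cells into substitutes for winning strategies, and these produce a measurable cardinal.

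For the negative result, a paradoxical decomposition of a certain space of oriented trees gives a finite family of flows on each tree. Determinacy shows that these flows cannot be ordinal definable. The ordinal definable sets form a Boolean algebra which is complete from the point of view of $\HOD$, and this is the counterexample.

\subsubsection*{Structure of the paper}

Section~\ref{sec:types} carries out the reduction to trees. Section~\ref{sec:stuck} extracts the large cardinals and proves the positive results. Section~\ref{sec:counter} constructs the counterexample, for which only Section~\ref{sec:basic} is needed, and concludes with the independence result (Theorem~\ref{thm:main}).

\subsubsection*{Preliminaries}

We use forcing, ordinal definability and basic facts on large cardinals as presented in~\cite{Jec}. Statements about generic ultrafilters over $V$ have their usual Boolean-valued meaning. Section~\ref{sec:measurable} also uses the admissibility of $L_\kappa[z]$, where $\kappa=\omega_1^z$ is the least ordinal not recursive in the real $z$; see~\cite{Bar}.

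\section{Types and generic orbits}\label{sec:types}

This section translates the problem into graph theory. The material on types is standard, and can be found in~\cite[Chapters 8 and 9]{Wag}.

\subsection{Basic definitions}\label{sec:basic}

Let a group $\Gamma$ act by automorphisms on a Boolean algebra $B$. The \newterm{type monoid} is the commutative monoid generated by symbols $[a]$ for $a\in B$, subject to $[0]=0$, $[\gamma a]=[a]$, and $[a\vee b]=[a]+[b]$ for disjoint $a$ and $b$. We write $s\le t$ if $s+r=t$ for some $r$.

Explicitly, $\sum_i[a_i]\le\sum_j[b_j]$ holds if and only if there is a \newterm{packing}. This consists of a finite partition of each $a_i$ and, for each piece $c$, an element $\gamma_c\in\Gamma$ and an index $j_c$ with $\gamma_c c\le b_{j_c}$, such that translated pieces with the same index are disjoint. Pieces of different partitions count as different.

\begin{defn}
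An element $a\in B$ is \newterm{paradoxical} if $2[a]\le[a]$. The action satisfies \newterm{Tarski's alternative} if for every non-paradoxical $a$ there is an invariant finitely additive $\mu\colon B\to[0,\infty]$ with $\mu(a)=1$.
\end{defn}

\begin{fact}[{Tarski, \cite[Theorem 9.1]{Wag}}]\label{fact:tarski}
Let $s$ be an element of a commutative monoid such that $(n+1)s\not\le ns$ for all $n$. Then some monoid homomorphism into $[0,\infty]$ maps $s$ to $1$.
\end{fact}

A weak form of cancellation suffices to apply this. The iteration below is in the spirit of degree splitting in distributed computing~\cite{GS}.

\begin{defn}
The action has the \newterm{halving property} if $4s\le 2t$ implies $s\le t$ for all types $s$ and $t$.
\end{defn}

\begin{lem}\label{lem:halving}
The halving property implies Tarski's alternative.
\end{lem}

\begin{proof}
Let $s=[a]$, and suppose that no invariant measure normalizes $a$. By Fact~\ref{fact:tarski}, $(n+1)s\le ns$ for some $n$, and hence $Ns\le ns$ for all $N$. For $2^j\ge n$ we get $4^j\cdot 2s\le 2^js$. Halving $j$ times gives $2s\le s$.
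\end{proof}

\subsection{Definability on a generic orbit}

\begin{conv}
Until the end of Section~\ref{sec:stuck}, the algebra $B$ is complete. We fix types $s=\sum_i[a_i]$ and $t=\sum_j[b_j]$, indexed by natural numbers, and a packing witnessing $4s\le2t$. Our aim is to prove $s\le t$. Passing to the subgroup generated by the elements used in the packing, we may assume that $\Gamma$ is countable.
\end{conv}

\begin{nota}
Let $G\subseteq B$ be a generic ultrafilter over $V$, and put
\[
O=\{\gamma G\mid\gamma\in\Gamma\},\qquad \Omega=O\times\Z,\qquad \lambda=\omega_1^{V[G]}.
\]
Every $H\in O$ is generic, has orbit $O$, and satisfies $V[H]=V[G]$. The group $\Gamma\times\Z$ acts transitively on $\Omega$, and we enumerate it in $V$ as $\delta_0,\delta_1,\dots$.

We also fix a parameter $p\in V$. It lists the ground model data above together with a well-ordering of $V_\eta$, where $\eta$ is large enough that $V_\eta$ contains these data and all nice names for subsets of $\nu\times\nu$, for $\nu=\max(|B|,\aleph_0)^+$. Note that $\lambda\le\nu$.
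\end{nota}

\begin{defn}
A set is \newterm{definable} if it is ordinal definable in $V[G]$ from $p$ and $O$. It is \newterm{$K$-definable} if the set $K$ is allowed as one further parameter. We write $W_K$ for the class of hereditarily $K$-definable sets.
\end{defn}

Individual elements of $O$ or of $K$ are not allowed as parameters. The class $W_K$ is an inner model of $\ZFC$ containing every element of the ground model's $V_\eta$.

\begin{rem}[Gluing]
The $K$-definable sets have a canonical well-ordering, uniformly in $K$. Suppose that each member $K$ of a definable family carries a $K$-definable object of some specified kind. Taking the least one gives a definable function on the family. We call this \newterm{gluing}, and also use it relative to further parameters.
\end{rem}

The next lemma rests on an argument of Frol\'ik~\cite{Fro}, and the one after it on the coloring argument of~\cite{KST}.

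\begin{lem}\label{lem:separate}
There is a definable injection $\Omega\to2^\omega$. In particular, $\Omega$ has a definable linear order.
\end{lem}

\begin{proof}
It suffices to find a countable subset of $B$, in $V$, that separates the elements of $O$. Given $\gamma\in\Gamma$, completeness and Zorn's lemma provide a maximal $b$ with $b\wedge\gamma b=0$. Let $c=\neg(b\vee\gamma b\vee\gamma^{-1}b)$. If $\gamma$ moved some $x\le c$, then one of $x\setminus\gamma x$ and $x\setminus\gamma^{-1}x$ would be a nonzero $d\le c$ with $d\wedge\gamma d=0$, and $b\vee d$ would contradict maximality. So $\gamma$ is the identity below $c$.

If $\gamma H\ne H$, it follows that $c\notin H$. Thus $H$ contains some $b'\in\{b,\gamma b,\gamma^{-1}b\}$, and $\gamma b'\in\gamma H\setminus H$. The translates of the elements $b$, as $\gamma$ varies, therefore form the required set.
\end{proof}

\begin{lem}\label{lem:mis}
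A $K$-definable locally finite simple graph whose vertices are finite subsets of $\Omega$ has a $K$-definable maximal independent set.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:separate}, we may regard the vertices as elements of $2^\omega$. Color each vertex by its shortest initial segment that no neighbor shares. Adjacent vertices receive different colors. Now go through the countably many colors in order, adding each vertex that has no neighbor among those already added.
\end{proof}

\subsection{Selections}

The packing determines a definable multigraph $\mathcal G$. Its vertices are the pairs $(H,i)\in\Omega$ with $a_i\in H$. Each vertex has four half-edges, numbered by $k<4$ and coded as the points $(H,4i+k)$ of $\Omega$.

In the partition of the $k$-th copy of $a_i$, exactly one piece $c$ belongs to $H$. If $c$ is sent into one of the two copies of $b_j$, we call $(\gamma_cH,j)$ the \newterm{target} of the half-edge. Since translated pieces in the same copy are disjoint, at most two half-edges share a target. Two half-edges with the same target form an edge, and the remaining half-edges dangle.

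\begin{defn}
A \newterm{selection} on a subgraph of $\mathcal G$ picks one of the subgraph's half-edges at each of its vertices, never picking both halves of an edge. A connected subgraph $K$ is \newterm{stuck} if it has no $K$-definable selection.
\end{defn}

\begin{lem}\label{lem:extend}
Let $K$ be connected. If some nonempty $K$-definable subgraph of $K$ has a $K$-definable selection, then $K$ is not stuck.
\end{lem}

\begin{proof}
Every vertex outside the subgraph picks its first half-edge in $K$ that leads closer to the subgraph.
\end{proof}

\begin{prop}\label{prop:tree}
If $s\not\le t$, then for some generic $G$, a component of $\mathcal G$ is a stuck $4$-regular tree.
\end{prop}

\begin{proof}
Suppose first that $\mathcal G$ has a definable selection for every $G$. Let $d_{ik}\in B$ be the Boolean value of the statement that $(G,i)$ is a vertex at which the least definable selection picks the $k$-th half-edge. All $H\in O$ give the same extension and the same orbit, hence the same least selection. Therefore
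\[
d_{ik}\in H\quad\Longleftrightarrow\quad\text{the $k$-th half-edge at $(H,i)$ is picked}
\]
for every $H\in O$. In particular, $d_{i0},\dots,d_{i3}$ partition $a_i$.

Cut $d_{ik}$ along the pieces $c$ of the $k$-th copy of $a_i$, and send $c\wedge d_{ik}$ by $\gamma_c$ into the corresponding $b_j$. If two of these translates overlapped in $b_j$, then for a generic $G$ containing the overlap, two different picked half-edges would have target $(G,j)$. So we have a packing for $s\le t$, contrary to assumption.

Hence there is a $G$ without a definable selection. By gluing, some component $T$ is stuck. By Lemma~\ref{lem:extend}, $T$ has no dangling half-edge. If $T$ had a cycle, counting loops and double edges, then Lemma~\ref{lem:mis} would give a nonempty $T$-definable family of vertex-disjoint cycles of minimal length. The linear order on $\Omega$ lets us orient each of them, which contradicts Lemma~\ref{lem:extend} again.
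\end{proof}

\section{Stuck trees and large cardinals}\label{sec:stuck}

We now work in an extension $V[G]$ in which a component $T$ of $\mathcal G$ is a stuck $4$-regular tree. The main step is Theorem~\ref{thm:count}, which already gives the consistency of a positive answer. Section~\ref{sec:measurable} then strengthens the conclusion.

\subsection{Cells and ports}

\begin{defn}
Let $K$ be a stuck tree with all degrees equal to $3$ or $4$. Let $M$ be its least $K$-definable maximal matching, which exists by Lemma~\ref{lem:mis}. The \newterm{cells} of $K$ are the components left after deleting the edges in $M$. The halves of these edges are the \newterm{ports}, and the two halves of an edge are \newterm{opposite}. We write $\partial C$ for the set of ports at vertices of a cell $C$.
\end{defn}

A vertex has at most one port, so all degrees in a cell are at least $2$. By maximality of $M$, every vertex of a cell is within distance $1$, in that cell, of a vertex with a port.

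We use this definition only for $K=T$ and for $K$ a cell of $T$; the latter is stuck by the next lemma. In both cases, $K$ can be recovered from any of its cells $C$. So every $K$-definable set is $C$-definable.

\begin{lem}\label{lem:cells}
\begin{enumerate}
\item Every cell of $K$ is stuck.
\item\label{it:finite} No cell $C$ has a nonempty finite $C$-definable set of ports.
\item\label{it:lose} Suppose that a $K$-definable rule declares exactly one port of each edge in $M$ to be the winner. Then some cell \newterm{loses}, meaning that none of its ports wins.
\end{enumerate}
\end{lem}

\begin{proof}
\begin{enumerate}
\item Otherwise, glue selections on the cells that are not stuck and apply Lemma~\ref{lem:extend}.
\item The least such port would give a $C$-definable vertex. Every vertex of $C$ could then pick its first half-edge in $C$ leading away from that vertex, contradicting (i).
\item Otherwise, let each vertex with a winning port pick it. Let every other vertex pick its first half-edge that leads closer to such a vertex within its own cell. This is a $K$-definable selection on $K$.\qedhere
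\end{enumerate}
\end{proof}

The advantage of cells over vertices is that they have room for infinitely many labels.

\begin{lem}\label{lem:labels}
For every cell $C$ and every ordinal $0<\beta<\lambda$, there is a $C$-definable surjection $\partial C\to\beta$.
\end{lem}

\begin{proof}
We identify ports with their vertices and measure distances in $C$. Call $P\subseteq\partial C$ \emph{$d$-dense} if every vertex of $C$ is within distance $d$ of $P$. Given such a $P$, let $Q\subseteq P$ be maximal with mutual distances greater than $2d+1$. Then $Q$ is $(3d+1)$-dense. So is $P\setminus Q$: for $q\in Q$, a vertex at distance $d+1$ from $q$ is within distance $d$ of a point of $P$, and that point cannot lie in $Q$. Starting from $\partial C$ and repeating this on the remainder, Lemma~\ref{lem:mis} gives a $C$-definable sequence of disjoint sets $P_n\subseteq\partial C$, with $P_n$ being $d_n$-dense for suitable integers $d_n$.

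Choose a name $\tau\in V_\eta$ that is forced to be a surjection $\omega\to\beta$ whenever $\beta$ is countable. Then $\tau^H$ is such a surjection for each $H\in O$, and $H\mapsto\tau^H$ is definable. For $r\in P_n$, put
\[
D(r)=\{\tau^H(m)\mid m\le n\text{ and some vertex $(H,i)$ of $C$ is within distance $d_n$ of }r\}.
\]
These sets are finite and nonempty, and they cover $\beta$ by density.

For each finite $D\subseteq\beta$, the set $\{r\mid D(r)=D\}$ is $C$-definable. By Lemma~\ref{lem:cells}\ref{it:finite}, it is empty or infinite. In the second case, Lemma~\ref{lem:separate} splits it into $|D|$ nonempty $C$-definable parts, which we label by the elements of $D$. Take the least such labeling for each $D$, and give all remaining ports the label $0$.
\end{proof}

\subsection{An inaccessible cardinal}

The rule in the next proof resembles Solovay's game for coding subsets of $\omega_1$; see~\cite[\S28]{Kan}.

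\begin{thm}\label{thm:count}
Let $\theta$ be a limit ordinal, and let $\mathcal C\in W_K$ be a set of functions $\theta\to2$. If the set $\Lambda$ of their proper initial segments is countable in $V[G]$, then so is $\mathcal C$.
\end{thm}

\begin{proof}
We may assume $\Lambda\ne\varnothing$. Since $\Lambda$ has a well-ordering in $W_K$, Lemma~\ref{lem:labels} and gluing give a $K$-definable labeling of the ports by elements of $\Lambda$ in which every cell sees every label. Of two opposite ports, call the one with the longer label \emph{senior}, breaking ties by the linear order on $\Omega$. Each $c\in\mathcal C$ gives a $K$-definable rule:
\[
\text{the senior port wins if and only if its label is an initial segment of }c.
\]
By Lemma~\ref{lem:cells}\ref{it:lose}, some cell loses under this rule.

Suppose that a cell $C$ loses under both $c$ and $c'$, where $c\neq c'$. Choose $\sigma\in\Lambda$ that is an initial segment of $c$ but not of $c'$, and a port of $C$ with label $\sigma$. This port is not senior, as it would then win under $c$. Hence the opposite port is senior and wins under both rules. Its label is a common initial segment of $c$ and $c'$ that is at least as long as $\sigma$, which is impossible.

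So different elements of $\mathcal C$ have disjoint nonempty sets of losing cells, and there are only countably many cells.
\end{proof}

\begin{cor}\label{cor:inacc}
The cardinal $\lambda$ is inaccessible in $W_K$, and hence in $V$.
\end{cor}

\begin{proof}
It is regular and uncountable in $W_K$. Working in $W_K$, suppose that $\theta<\lambda$ is the least cardinal with $2^\theta\ge\lambda$. By regularity, there are fewer than $\lambda$ binary sequences of length less than $\theta$. These form a countable set in $V[G]$, while the sequences of length $\theta$ do not. This contradicts Theorem~\ref{thm:count}. The statement for $V$ follows because $W_K$ contains all ground model subsets of $\lambda$.
\end{proof}

\begin{cor}\label{cor:small}
Every group action on a complete Boolean algebra $B$ has the halving property, and satisfies Tarski's alternative, in each of the following cases:
\begin{enumerate}
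\item forcing with $B$ preserves $\omega_1$;
\item $B$ has the $\rho$-chain condition for some infinite cardinal $\rho$ smaller than every inaccessible cardinal;
\item there is no inaccessible cardinal.
\end{enumerate}
\end{cor}

\begin{proof}
In none of these cases can $\lambda$ be inaccessible in $V$; in (ii), we have $\lambda\le\rho^+$. Now combine Proposition~\ref{prop:tree}, Corollary~\ref{cor:inacc} and Lemma~\ref{lem:halving}.
\end{proof}

\subsection{A measurable cardinal}\label{sec:measurable}

We next adapt Solovay's proof that determinacy makes $\omega_1$ measurable, together with the idea behind Moschovakis's coding lemma~\cite[\S28]{Kan}. A losing cell will serve as a winning strategy for its opponent, since it displays a successful reply to every label. For this, labels must be able to name cells.

In this subsection, all cells are cells of $T$. Of two opposite ports, we call one \newterm{first} and the other \newterm{second}, according to the linear order on $\Omega$.

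\begin{lem}\label{lem:full}
For every cell $C$, either its first ports or its second ports admit a $C$-definable surjection onto $\Omega\times\omega$.
\end{lem}

\begin{proof}
By Corollary~\ref{cor:inacc} with $K=C$, we have $\omega_1^{W_C}<\lambda$. Lemma~\ref{lem:labels} maps $\partial C$ onto $\omega_1^{W_C}$. The ports of one of the two kinds form a set $P$ whose image $I$ is uncountable in $W_C$. Let $P_\xi\subseteq P$ be the fiber over $\xi\in I$.

Write $\xi\preceq\zeta$ if there is a $C$-definable injection $P_\xi\to P_\zeta$. This preorder belongs to $W_C$, and it is total. Indeed, at step $n$ match every unmatched $u\in P_\xi$ to $\delta_nu$, provided that the latter is an unmatched element of $P_\zeta$. By transitivity, one of the two sets is exhausted.

In a total preorder, at most $n$ elements have exactly $n$ upper bounds. As $I$ is uncountable in $W_C$, some $\xi$ therefore has infinitely many upper bounds. Choosing a sequence of them in $W_C$ gives a $C$-definable injection $P_\xi\times\omega\to P$. Finally, $(u,\langle m,e\rangle)\mapsto(\delta_mu,e)$ maps $P_\xi\times\omega$ onto $\Omega\times\omega$. Any unused port $q$ can be sent to $(q,0)$.
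\end{proof}

By gluing, we obtain a $T$-definable labeling of all ports by $\Omega\times\omega$, and a \newterm{role}, first or second, for each cell. A port is \newterm{active} if its kind is the role of its cell. Every cell sees every label on its active ports.

\begin{nota}
For $u\in\Omega$, let $z_u$ be a real that codes, in a fixed way, the multiplication table of $\Gamma\times\Z$ and the pullback along $m\mapsto\delta_mu$ of the following structure: equality, the tree $T$, its division into cells, and the ports with their kinds, roles and labels. All the $z_u$ are Turing equivalent. We fix one of them, call it $z$, and put $\kappa=\omega_1^z$. ``Recursive'' will mean recursive in $z$, with points of $\Omega$ represented by their indices and cells by any of their vertices.

For a label $a=(u,e)$, run the $e$-th program with oracle $z_u$ and parameter $n$. If it computes the characteristic function of a well-ordering of a subset of $\omega$, let $a(n)<\kappa$ be the order type. Otherwise, let $a(n)=\infty$.
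\end{nota}

Every limit ordinal $0<\alpha<\kappa$ equals $\sup_na(n)$ for some label with all $a(n)<\alpha$. To see this, take the initial segments of a recursive well-ordering of type $\alpha$.

\begin{defn}
For opposite ports, the first with label $a$ and the second with label $b$, consider the list
\begin{equation}\label{eq:list}
a(0),\ b(0),\ a(1),\ b(1),\ \dots
\end{equation}
If $\infty$ occurs, the port responsible for its first occurrence is \newterm{at fault}. A cell is \newterm{sound} if no port opposite to one of its active ports is at fault.

For a sound cell $C$, let $E_C$ be the set of limit ordinals $0<\alpha<\kappa$ with the following property. Whenever an active port of $C$ has label $a$ and its opposite has label $a'$,
\[
a(0),\dots,a(n)<\alpha\quad\Longrightarrow\quad a'(n)<\alpha\qquad\text{for all }n.
\]
\end{defn}

\begin{lem}\label{lem:bound}
If $(C_i)_{i<\omega}$ is a recursive sequence of sound cells, then $\bigcap_iE_{C_i}$ is unbounded in $\kappa$.
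\end{lem}

\begin{proof}
For $\xi<\kappa$, consider the triples $(i,q,n)$ such that $q$ is an active port of $C_i$ whose label satisfies $a(0),\dots,a(n)<\xi$. Whether a recursive relation is a well-ordering of type less than $\xi$ is decided by a recursion of length $\xi$. So the set of these triples belongs to $L_\kappa[z]$, and is a $\Sigma_1$ function of $\xi$ there.

For each such triple, soundness gives $a'(n)\ne\infty$, where $a'$ is the opposite label. By admissibility, there is a $\Sigma_1$ function $g\colon\kappa\to\kappa$ such that $g(\xi)$ exceeds $\xi$ and all these ordinals $a'(n)$. Again by admissibility, $\sup_kg^k(\xi)<\kappa$, and this ordinal lies in every $E_{C_i}$.
\end{proof}

\begin{thm}\label{thm:measurable}
In $W_T$, the family
\[
\mathcal U=\{S\in W_T\mid S\subseteq\kappa\text{ and }E_C\subseteq S\text{ for some sound cell }C\}
\]
is a nonprincipal countably complete ultrafilter on $\kappa$. In particular, $W_T$ has a measurable cardinal.
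\end{thm}

\begin{proof}
The family is $T$-definable, so it belongs to $W_T$. Given $S\subseteq\kappa$ in $W_T$, consider the following rule. A port at fault loses, and if neither port is at fault, the first one wins if and only if the supremum of~\eqref{eq:list} lies in $S$. Let $C$ be a losing cell, which is necessarily sound. For $\alpha\in E_C$, choose an active port of $C$ whose label has all $a(n)<\alpha$ and $\sup_na(n)=\alpha$. Then neither side is at fault, and~\eqref{eq:list} has supremum $\alpha$. Hence $E_C\cap S=\varnothing$ if the role of $C$ is first, and $E_C\subseteq S$ if it is second. Thus $\mathcal U$ contains $S$ or $\kappa\setminus S$.

It now suffices to show that $\bigcap_nS_n$ is unbounded for every sequence $(S_n)\in W_T$ of members of $\mathcal U$. Indeed, $\mathcal U$ is upward closed, and if such an intersection were not in $\mathcal U$, we could add its complement to the sequence.

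For this step, we read a label $(u,e)$ differently: $e$ codes a finite sequence $(m_0,\dots,m_{r-1})$, and $r$ is the \emph{length} of the label. Call the label \emph{correct} if for each $n<r$, the point $\delta_{m_n}u$ is a vertex of a sound cell $C$ with $E_C\subseteq S_n$. There are correct labels of every length. Let the first port win if and only if its label is correct and the opposite label is either incorrect or not longer. Consider a losing cell.
\begin{itemize}
\item Suppose that its role is first. Opposite to each active port with a correct label, there is a longer correct label. We start with length $0$ and repeatedly search for an active port carrying the current label. This gives a recursive sequence of correct labels of unbounded length.
\item Suppose that its role is second. All labels opposite to its active ports are correct, and those opposite to a correct label are at least as long as that label. Enumerating them again gives a recursive sequence of correct labels of unbounded length.
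\end{itemize}
In both cases, let $C_n$ be the cell named in position $n$ by the earliest label of length greater than $n$. Then $(C_n)$ is a recursive sequence of sound cells with $E_{C_n}\subseteq S_n$, and Lemma~\ref{lem:bound} applies.

The last assertion holds because the least cardinal carrying such an ultrafilter is measurable~\cite[Chapter 10]{Jec}.
\end{proof}

\begin{cor}\label{cor:sharp}
If $0^\sharp$ does not exist, for instance if $V=L$, then every group action on a complete Boolean algebra has the halving property and satisfies Tarski's alternative.
\end{cor}

\begin{proof}
Otherwise, by Lemma~\ref{lem:halving}, Proposition~\ref{prop:tree} and Theorem~\ref{thm:measurable}, some $V[G]$ has an inner model with a measurable cardinal. Then $0^\sharp$ exists in $V[G]$, and set forcing cannot add it.
\end{proof}

\section{Counterexamples and independence}\label{sec:counter}

We now turn to the negative direction. By \newterm{OD determinacy}, we mean the determinacy of all games of length $\omega$ on the natural numbers whose payoff sets are ordinal definable. No real parameters are allowed.

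\subsection{A space of oriented trees}

\begin{defn}
A \newterm{pattern} is a tree whose edges are oriented and colored by $1,\dots,6$, such that every vertex has two entering and three leaving edges, with five different colors. We write $X$ for the set of isomorphism classes $[U,v]$ of patterns $U$ with a distinguished vertex $v$.
\end{defn}

Naming each vertex by the color word of the path from $v$ identifies $X$ with a closed subset of a Cantor space. Let $g_k$ move a vertex across its edge of color $k$, and fix it if there is no such edge. This defines actions of the free product $\Gamma_6=(\Z/2)^{*6}$ on $X$ and on the vertices of every pattern. The map $v\mapsto[U,v]$ is equivariant.

\begin{lem}\label{lem:nomean}
There is no invariant finitely additive probability measure on the clopen subsets of $X$.
\end{lem}

\begin{proof}
Let $A_k^+$ and $A_k^-$ be the sets where an edge of color $k$ leaves, respectively enters, the distinguished vertex. Then $g_kA_k^+=A_k^-$, so such a measure would satisfy
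\[
3=\sum_k\mu(A_k^+)=\sum_k\mu(A_k^-)=2.\qedhere
\]
\end{proof}

\subsection{Games and flows}

The following lemma combines strategies in the manner of Marks~\cite{Mar}.

\begin{lem}\label{lem:games}
Assume OD determinacy. Let $\Pi_0,\dots,\Pi_N$ be ordinal definable, isomorphism-invariant properties of an edge in a pattern. Suppose that
\begin{enumerate}
\item every edge has $\Pi_0$;
\item for $i<N$, if both edges entering a vertex have $\Pi_i$, then some edge leaving it has $\Pi_{i+1}$.
\end{enumerate}
Then some edge in some pattern has $\Pi_N$.
\end{lem}

\begin{proof}
In the game $\mathsf G(k,i)$, the players Tail and Head build a pattern around an oriented edge $e$ of color $k$, each on the corresponding side of $e$. In round $r\ge0$, Tail supplies the missing edges, with orientations and colors, at all vertices on its side at distance $r$ from the tail of $e$. Head then does the same on the other side. Each move is chosen from a nonempty finite set. Tail wins if $e$ has $\Pi_i$ in the resulting pattern. These games are determined by assumption.

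We claim that for each $i$, Tail has a winning strategy in $\mathsf G(k,i)$ for at least two colors $k$. This is clear for $i=0$. Suppose that it holds for $i$, with colors $k_1$ and $k_2$, but fails for $i+1$. Among the other four colors, there are then three, say $l_1,l_2,l_3$, for which Head has a winning strategy in $\mathsf G(l,i+1)$.

Start with a vertex $v$ whose entering edges have colors $k_1,k_2$ and whose leaving edges have colors $l_1,l_2,l_3$. Let each of the five strategies build the branch beyond its edge, treating the rest of the tree as the play of its opponent. The opponent's move in round $0$ is given by the edges at $v$. Its move in round $r+1$ consists of the moves of the other four strategies in round $r$. So the construction proceeds by recursion on $r$. In the resulting pattern, both edges entering $v$ have $\Pi_i$ and no edge leaving $v$ has $\Pi_{i+1}$, contradicting (ii).

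The claim for $i=N$ proves the lemma.
\end{proof}

The total flow of a paradoxical decomposition is not enough for a contradiction, since the constant flow $1$ already has positive divergence. We therefore also record the height at which the transported mass starts.

\begin{prop}\label{prop:noparadox}
Assume OD determinacy. Then $X$ has no paradoxical decomposition with ordinal definable pieces.
\end{prop}

\begin{proof}
Suppose that there is a packing for $2[X]\le[X]$ with ordinal definable pieces, and let $R$ bound the word lengths of its group elements. In a pattern $U$, put two tokens on each vertex $u$, one for each of the two partitions. Send each token along the geodesic to $\gamma_cu$, where $c$ is the piece of its partition containing $[U,u]$. No two tokens end at the same vertex $v$, because $[U,v]$ determines the piece $c$, and then $u=\gamma_c^{-1}v$.

Let $h$ be an integer-valued function on the vertices that increases by $1$ along each oriented edge. It is unique up to a constant. For an edge $e$ with tail $v$, let $F(e)$ be the number of tokens crossing $e$ forwards minus the number crossing it backwards. For $j\in\Z$, let $F_j(e)$ be the same count restricted to tokens that start at height at most $h(v)-j$. A token crossing $e$ starts within distance $R$ of $v$. Hence there is an integer $L$, depending only on $R$, with
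\[
|F|\le L,\qquad F_{-R}=F,\qquad F_{R+1}=0.
\]
Two tokens start at each vertex $v$, and at most one ends there. Therefore
\begin{align}
\sum_{e\text{ leaving }v}F(e)&\ \ge\ \sum_{e\text{ entering }v}F(e)+1,\label{eq:total}\\
\sum_{e\text{ leaving }v}F_{j+1}(e)&\ \ge\ \sum_{e\text{ entering }v}F_j(e)-1.\label{eq:partial}
\end{align}
For the second inequality, note that both sums count exactly the tokens starting at height at most $h(v)-j-1$.

Now consider the following finite list of ordinal definable properties:
\[
F\ge-L,\quad F\ge-L+1,\quad\dots,\quad F=F_{-R}\ge1,\quad F_{-R+1}\ge1,\quad\dots,\quad F_{R+1}\ge1.
\]
If both entering edges have $F\ge m$ with $m\le0$, then by~\eqref{eq:total} the three leaving edges carry a total of at least $2m+1>3m$. So one of them has $F\ge m+1$. If both entering edges have $F_j\ge1$, then by~\eqref{eq:partial} some leaving edge has $F_{j+1}\ge1$. Lemma~\ref{lem:games} thus gives an edge with $F_{R+1}\ge1$, which is impossible.
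\end{proof}

\subsection{The independence theorem}

It remains to obtain a complete algebra, for which we use Vop\v{e}nka's construction~\cite[Theorem 15.46]{Jec}.

\begin{thm}\label{thm:counter}
Assume OD determinacy. Then in $\HOD$, the group $\Gamma_6$ acts on a nonzero complete Boolean algebra whose unit is not paradoxical, and which has no invariant finitely additive probability measure.
\end{thm}

\begin{proof}
Let $\mathcal D$ be the algebra of ordinal definable subsets of $X$. It is invariant under $\Gamma_6$ and contains the clopen sets. The canonical well-ordering gives an ordinal definable bijection between $\mathcal D$ and an ordinal. Transporting the operations and the action, we get a Boolean algebra $B\in\HOD$ with an action in $\HOD$.

A subset of $B$ in $\HOD$ corresponds to an ordinal definable subfamily of $\mathcal D$, whose union again lies in $\mathcal D$. So $B$ is complete in $\HOD$. An invariant probability measure on $B$ would contradict Lemma~\ref{lem:nomean}, and a paradoxical decomposition of its unit would contradict Proposition~\ref{prop:noparadox}.
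\end{proof}

\begin{fact}[{Woodin, building on Kechris and Solovay~\cite{KS}; see~\cite{KW}}]\label{fact:od}
The theory $\ZFC$ + OD determinacy is equiconsistent with $\ZFC$ + ``there is a Woodin cardinal''.
\end{fact}

\begin{thm}[Independence of Tarski's alternative]\label{thm:main}
Let $\mathsf{TA}$ be the statement that every group action on a complete Boolean algebra either has an invariant finitely additive probability measure or makes the unit paradoxical.
\begin{enumerate}
\item If $\ZFC$ is consistent, then so is $\ZFC+\mathsf{TA}$.
\item If $\ZFC$ with a Woodin cardinal is consistent, then so is $\ZFC+\neg\mathsf{TA}$.
\item If $\ZFC+\neg\mathsf{TA}$ is consistent, then so is $\ZFC$ with a measurable cardinal.
\end{enumerate}
\end{thm}

\begin{proof}
By Corollary~\ref{cor:sharp}, $\mathsf{TA}$ holds in $L$, which gives (i). Since $\HOD$ satisfies $\ZFC$, (ii) follows from Fact~\ref{fact:od} and Theorem~\ref{thm:counter}. For (iii), combine Lemma~\ref{lem:halving}, Proposition~\ref{prop:tree} and Theorem~\ref{thm:measurable}.
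\end{proof}

\subsection{Towards the exact consistency strength}

Theorem~\ref{thm:main} places the consistency strength of $\neg\mathsf{TA}$ between one measurable cardinal and one Woodin cardinal. We have not determined it exactly. A natural approach is to ask whether $\lambda$ is always Woodin in $W_T$, by adapting the arguments of~\cite{KW} to losing cells. The difficulty is that those arguments reuse strategies as real parameters, whereas a single point of the orbit already defines a selection. We also do not know whether sufficiently large cardinals refute $\mathsf{TA}$ in $V$ itself, since our counterexample lives in an inner model.

{\footnotesize
\begin{thebibliography}{AEK13}

\bibitem[AE14]{AE}
P. Ara and R. Exel. Dynamical systems associated to separated graphs, graph algebras, and paradoxical decompositions. \emph{Adv. Math.} 252, 2014.

\bibitem[AEK13]{AEK}
P. Ara, R. Exel and T. Katsura. Dynamical systems of type $(m,n)$ and their $C^*$-algebras. \emph{Ergodic Theory Dynam. Systems} 33, 2013.

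\bibitem[Bar75]{Bar}
J. Barwise. \emph{Admissible Sets and Structures}. Springer, 1975.

\bibitem[BBW26]{BBW}
A. Bernshteyn, M. Bowen and F. Weilacher. Measurable matchings in unbalanced graphs. arXiv:2606.11558, 2026.

\bibitem[Fre12]{Fre}
D. H. Fremlin. \emph{Measure Theory, Volume 3: Measure Algebras}. Second edition, Torres Fremlin, 2012.

\bibitem[Fro68]{Fro}
Z. Frol\'ik. Fixed points of maps of extremally disconnected spaces and complete Boolean algebras. \emph{Bull. Acad. Polon. Sci.} 16, 1968.

\bibitem[GL90]{GL}
R. J. Gardner and M. Laczkovich. The Banach--Tarski theorem on polygons, and the cancellation law. \emph{Proc. Amer. Math. Soc.} 109, 1990.

\bibitem[GS17]{GS}
M. Ghaffari and H.-H. Su. Distributed degree splitting, edge coloring, and orientations. \emph{Proceedings of SODA}, 2017.

\bibitem[Jec03]{Jec}
T. Jech. \emph{Set Theory}. Third edition, Springer, 2003.

\bibitem[Kan03]{Kan}
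A. Kanamori. \emph{The Higher Infinite}. Second edition, Springer, 2003.

\bibitem[KS85]{KS}
A. S. Kechris and R. M. Solovay. On the relative consistency strength of determinacy hypotheses. \emph{Trans. Amer. Math. Soc.} 290, 1985.

\bibitem[KST99]{KST}
A. S. Kechris, S. Solecki and S. Todorcevic. Borel chromatic numbers. \emph{Adv. Math.} 141, 1999.

\bibitem[KW10]{KW}
P. Koellner and W. H. Woodin. Large cardinals from determinacy. In \emph{Handbook of Set Theory}, Springer, 2010.

\bibitem[Mar16]{Mar}
A. Marks. A determinacy approach to Borel combinatorics. \emph{J. Amer. Math. Soc.} 29, 2016.

\bibitem[MU16]{MU}
A. Marks and S. Unger. Baire measurable paradoxical decompositions via matchings. \emph{Adv. Math.} 289, 2016.

\bibitem[Tar38]{Tar}
A. Tarski. Algebraische Fassung des Ma{\ss}problems. \emph{Fund. Math.} 31, 1938.

\bibitem[Tru90]{Tru}
J. K. Truss. The failure of cancellation laws for equidecomposability types. \emph{Canad. J. Math.} 42, 1990.

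\bibitem[Wag85]{Wag}
S. Wagon. \emph{The Banach--Tarski Paradox}. Cambridge University Press, 1985.

\end{thebibliography}}

\end{document}
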